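# Hyperbolicity of renormalization for multicritical circle maps of bounded type with arbitrary real critical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a uniformly hyperbolic renormalization attractor for analytic circle maps of bounded type with any number $N$ of critical points and any real critical exponents greater than one. The unstable dimension is $N$, and the local stable manifolds are the conjugacy classes. The key step is that the power map strictly increases the $H^{3/2}$ energy of vector fields.

## 1. Introduction

Put $p_d(x)=x|x|^{d-1}$. An *analytic multicritical circle map* is an orientation-preserving circle homeomorphism that is a local analytic diffeomorphism except at points $c_0,\dots,c_{N-1}$. Near $c_k$ it has the form $\phi\circ p_{d_k}\circ\psi$, where $d_k>1$, the maps $\phi,\psi$ are analytic diffeomorphisms, and $\psi(c_k)=0$. Its *signature* records its irrational rotation number and the invariant measures of the arcs between critical points. Let $BT_B$ be the set of irrationals in $(0,1)$ whose partial quotients are at most $B$.

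### Previous results

Hyperbolicity of renormalization was known in the following cases.

- One critical point with an odd integer exponent, for all irrational rotation numbers (Yampolsky [Y1, Y2, Y3]).
- One critical point with an exponent sufficiently close to an odd integer $\ge3$, for bounded type (Gorbovickis–Yampolsky [GY1]).
- Two cubic critical points, for periodic combinatorics (Yampolsky [Y4]) and for bounded type (Estevez–Yampolsky [EY], building on [ESY]).

For any number of critical points with odd integer exponents and bounded type, exponential convergence and $C^{1+\beta}$ rigidity are given in [GY2], without hyperbolicity.

### New results

We remove both the restriction on the number of critical points and the restriction on their exponents. As in [EY], we treat analytic maps of bounded type.

Fix integers $N,B\ge1$ and a real number $D>1$. In §2 we define a Banach space $E$. For each $d\in[1,D]^N$, its real points represent circle maps factored into $N$ maps with one singular point each. Signatures of type bounded by $B$ are encoded by points $\tau$ of a compact set $\Sigma\subset\mathbb R^N$.

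Renormalization has finitely many branches $R_e$, defined over compact sets $\Sigma_e$ that cover $\Sigma$. Where these sets overlap, any branch may be used. For $N=1$ they can be chosen disjoint. Each branch permutes the exponents and acts on signatures. An *itinerary* is a sequence $(e^n,d^n,\tau^n)$ compatible with these actions, with $\tau^n\in\Sigma_{e^n}$.

**Theorem A.** There are branches $R_e$ as above and a compact set $\mathcal K\subset[1,D]^N\times E^{\mathbb R}$ with the following properties.

1. $R_e$ is compact and analytic, jointly in $(d,F)$, near $\mathcal K\cap\{\tau\in\Sigma_e\}$, and maps this set into $\mathcal K$. Every analytic multicritical circle map with $N$ critical points, exponents at most $D$ and rotation number in $BT_B$ has a renormalization in $\mathcal K$.
2. Every bi-infinite itinerary is realized by exactly one orbit $(F^n)$ in $\mathcal K$. This orbit depends analytically on $d$.
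3. These orbits are uniformly hyperbolic with exactly $N$ unstable directions. That is, there are invariant splittings $E=E^s_n\oplus E^u_n$ with uniformly bounded projections and $\dim E^u_n=N$, such that the derivative in $F$ contracts $E^s$ and expands $E^u$ exponentially. The constants depend only on $N,B,D$.
4. The local stable manifold of $F^0$ is an analytic submanifold of codimension $N$ and depends continuously on the orbit. Near $F^0$, its real points are exactly those with the signature of $F^0$.
5. Forward orbits in $\mathcal K$ accumulate only on the orbits in (2). Two forward orbits with the same itinerary approach each other at a uniform exponential rate.

Colliding critical orbits are included. The case $N=2$, $d=(3,3)$ is the setting of [EY], in a different function space.

**Corollary B.** Two analytic multicritical circle maps with the same real exponents $d_k\in(1,D]$ and the same signature of type bounded by $B$ are $C^{1+\beta}$ conjugate, where $\beta=\beta(N,B,D)>0$.

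For exponents away from the odd integers, both statements are new even when $N=1$.

### Method

We exclude bounded orbits of the derivative and deduce hyperbolicity from this. The criterion is due to Sacker and Sell [SS] and was used for multimodal renormalization by Smania [Sm]. Our factorization follows the triples of [EY] and Smania's extended maps. Our gluing construction is in the spirit of [GoY].

The new ingredient replaces the usual argument with invariant line fields, which needs integer exponents. A bounded orbit of the derivative produces an infinitesimal conjugacy. Its $H^{3/2}$ (Weil–Petersson [NV]) energy, cut off at small scales, is unchanged by a full cycle of the dynamics. On the other hand, every critical point adds energy at every scale where the conjugacy is nontrivial. So the conjugacy is trivial. We then obtain uniqueness and the unstable dimension by deforming all exponents to $1$.

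## 2. The function space

Extend $p=p_d$ holomorphically to $\operatorname{Re}z\ne0$. For small $r>0$ let $S=\{|\operatorname{Im}z|<r/2\}/\mathbb Z$ and $S^\circ=S\setminus\{\operatorname{Re}z=0\}$. A *presentation* is a triple $(t,V,W)$, where $t\in\mathbb C$, $V\in H^\infty(S)$, and $W$ is bounded and holomorphic on the bidisc of radius $r$.

Fix a smooth cutoff $\chi$ that equals $1$ on $[-r/4,r/4]$ and is supported in $(-r/2,r/2)$. On $S^\circ$ put $W^\flat(z)=\chi(\operatorname{Re}z)W(z,p(z))$. The function $\bar\partial W^\flat$ is bounded and vanishes near the slit. Let $\mathcal CW$ be its Cauchy transform over $S$, with kernel $\cot\pi(z-\zeta)$. Then
$$w=V+W^\flat-\mathcal CW$$
is holomorphic on $S^\circ$. Near $0$ it equals $\tilde W(z,p(z))$, with $\tilde W$ holomorphic. The presentation defines the map
$$F(x)=t+Z^{-1}\int_0^x|\sin\pi s|^{d-1}e^{w(s)}\,ds,$$
where $Z$ is chosen so that $F(x+1)=F(x)+1$. Near $0$,
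$$F(x)=t+p(x)\,U(x,p(x)),\qquad d\,U+xU_x+d\,yU_y=Z^{-1}\Big(\frac{\sin\pi x}{x}\Big)^{d-1}e^{\tilde W}. \tag{2.1}$$
Explicitly, if $G$ is the last expression, then $U(x,y)=\int_0^1s^{d-1}G(sx,s^dy)\,ds$. These formulas are analytic in $d$ and in the presentation.

Conversely, suppose a lifted circle homeomorphism is an analytic diffeomorphism off $\mathbb Z$ and has the form (2.1) with $U(0,0)>0$. Define $w$ and $\tilde W$ by the same formulas with $Z=1$. For small $r$, the map has the presentation
$$\big(F(0),\ w-\tilde W^\flat+\mathcal C\tilde W,\ \tilde W\big). \tag{2.2}$$
This applies to singularities $\phi\circ p\circ\psi$. Presentations are not unique, but renormalization will contract the redundant directions.

Let $E$ be the Banach space of $N$-tuples of presentations. The radius $r$ is fixed in §4. A real $F\in E$ and a vector $d\in[1,D]^N$ define a *chain* of maps $F_k$, $k\in\mathbb Z$, with $F_{k+N}=F_k$. We regard $F_k$ as a map from "line $k$" to "line $k+1$".

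Suppose $F_{N-1}\circ\dots\circ F_0$ has irrational translation number $\rho$. Then there are unique continuous nondecreasing maps $H_k$, commuting with $x\mapsto x+1$, and unique numbers $\tau_k$, both $N$-periodic in $k$, such that
$$H_k(0)=0,\qquad H_{k+1}\circ F_k=H_k+\tau_k .$$
By unique ergodicity they depend continuously on the chain. The *signature* is $\tau=(\tau_0,\dots,\tau_{N-1})$, and $\sum\tau_k=\rho$. Put
$$\Sigma=\{\tau\in[-2,2]^N:\ \textstyle\sum\tau_k\in BT_B\}.$$

**Factoring a circle map.** Let $f$ be the lift of an analytic multicritical map, with critical points $0=c_0<\dots<c_{N-1}<1$. For $0\le k\le N$, give the circle the analytic structure in which $f$ is a chart near $c_i$ for $i<k$, and the identity is a chart elsewhere. Choose lifted global analytic coordinates $\iota_k$ with $\iota_0=\mathrm{id}$, $\iota_N=f$, and $\iota_k(c_k)=0$ for $k<N$.

Then $F_k=\iota_{k+1}\circ\iota_k^{-1}$ is a chain whose composition is $f$. If $\mu$ is the invariant measure, then $\tau_k=-\mu[c_k,c_{k+1}]$ for $k<N-1$, and $\tau_{N-1}=\rho+\mu[0,c_{N-1}]$.

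**The planar picture.** A *leaf* is a full orbit of the chain. The function $u=H_k(x)-(\tau_0+\dots+\tau_{k-1})$ is constant on leaves. Write $x=h_k(u)$ for its inverse, which exists by Lemma 1 below.

Draw line $k$ horizontally at height $s=k$ in the $(u,s)$-plane. For each integer on line $k$, draw a *singular point* on its leaf at height $k+\frac12$. The singular points form $N$ orbits of the lattice $\Gamma$ generated by $(1,0)$ and $(-\rho,N)$. Their labels, and the action of $\Gamma$ on the labels, do not depend on the chain.

## 3. A priori bounds

Let $\mathcal B$ be a bounded set of real chains, presented with some radius, with $d\in[1,D]^N$ and $\rho\in BT_B$. *A priori constants*, written $C$ or implied by $\asymp$, depend only on $N,B,D$. Constants $C'$ may also depend on $\mathcal B$.

Put $\delta(z)=\operatorname{dist}(z,\mathbb Z)$. On the region $|\operatorname{Im}z|\le\min(r/4,\delta(\operatorname{Re}z))$ we have $|w'|\le C'$ and $|w''|\le C'(1+(d-1)/\delta)$. Since $F''/F'=(d-1)\pi\cot\pi z+w'$, the Schwarzian derivative satisfies
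$$|SF_k|\le C\delta^{-2}+C'\ \text{ on this region},\qquad SF_k\le C'\ \text{ on }\mathbb R\setminus\mathbb Z. \tag{3.1}$$
For the second bound, use $SF\le-(d-1)\delta^{-2}+w''$.

For three adjacent intervals $L,M,R$ with union $T$, put $X=|L||R|/(|L\cup M||M\cup R|)$. On any interval, $\max F_k'$ is at most $C'$ times the mean of $F_k'$, and at most $C$ times the mean if the interval is short. So $F_k$ multiplies $X$ by at most $C'$, or by at most $C$ for short intervals. If $T$ is short and contains no integer, (3.1) improves the factor to $\exp(C'|T|^2)$.

Hence, along an orbit of $T$ with overlap multiplicity at most $A$, the cross-ratio $X$ grows by a factor of at most $C'(A)$. If all the intervals are sufficiently short, the factor is at most $C(A)$.

**Lemma 1** (after Herman and Świątek; see [Sw]). The $h_k$ are $C'$-quasisymmetric homeomorphisms. They are $C$-quasisymmetric at scales below some $\varepsilon_0(\mathcal B)$.

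*Proof.* Initially let $h_k$ be any monotone right inverse. Let $P_m/q_m$ be the convergents of $\rho$, and put $\theta_m=|q_m\rho-P_m|$. Given a small $\varepsilon$, choose $m$ with $4\theta_m\le\varepsilon<4(B+1)\theta_m$. Let $f$ be the $N$-step return map of line $k$, and let $g=f^{q_m}-P_m$.

Let $M$ be a shortest interval with endpoints $x,g(x)$. The triple $g^{-1}M,M,gM$ has $X\ge1/4$. Put $M_j=f^{-j}M$. The cross-ratio estimate gives $|g^{\pm1}M_j|\ge|M_j|/C'$ for $0\le j\le Cq_m$.

Let $A=4B+6$. Given $u$, choose $j\in[Aq_m,\,Aq_m+q_m+q_{m+1}]$ such that the $u$-image of $M_j$ contains $u$. The interval $g^iM_j$ is an integer translate of $M_{j-iq_m}$. So the intervals $g^iM_j$ with $|i|\le A$ have comparable lengths. Each of $[h_k(u-\varepsilon),h_k(u)]$ and $[h_k(u),h_k(u+\varepsilon)]$ contains one of them and is covered by them.

This proves quasisymmetry, and with it a uniform modulus of continuity. For small $\varepsilon$, all the intervals used are therefore short, and the same argument gives an a priori constant. ∎

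Call an interval diffeomorphism *tame* if, after both intervals are affinely normalized to $[0,1]$, it extends univalently to the $1/C$-neighbourhood of $[0,1]$ with derivative of modulus in $[1/C,C]$. Restrictions, inverses and compositions of boundedly many tame maps are tame. Write $aI$ for the interval concentric with $I$ of length $a|I|$.

**Lemma 2.** Let $I$ be a $u$-interval and let $|k-k'|\le A/|I|$. Suppose no singular point lies over $3I$ between heights $k$ and $k'$. If $|I|$ is small in terms of $\mathcal B$ and $A$, then $h_{k'}\circ h_k^{-1}$ is tame on $h_k(I)$, with constant $C(A)$.

*Proof.* Assume $k<k'$. Put $I_j=h_j(2I)$, and let $G_j$ be the normalized map $I_k\to I_j$. The real Koebe principle [MS, IV.1] says that a cross-ratio bound and definite space around the image give bounded distortion. With Lemma 1, it gives $G_j'\asymp1$.

Let $\delta_j=\operatorname{dist}(I_j,\mathbb Z)$. Consider the indices $j$ for which $H_j(I_j)$ has distance about $2^i|I|\le\varepsilon_0$ from $\mathbb Z$. Bounded overlap and quasisymmetry give $\sum|I_j|/\delta_j\le C$ over these indices, and $|I_j|/\delta_j\le C2^{-i/C}$ for each of them. The remaining indices have $\delta_j\ge1/C'$, and $\sum_j|I_j|^2\to0$ as $|I|\to0$. Thus
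$$\sum_j|I_j|^2\,(C\delta_j^{-2}+C')\le C. \tag{3.2}$$

So $|SG_j|\le C$ on $[0,1]$. The function $\nu=G_j''/G_j'$ solves $\nu'=SG_j+\nu^2/2$ without blowing up. Hence $|\nu|\le C$ on the part corresponding to $I$.

Take a disc of small a priori radius around a point $x$ of that part. Suppose inductively that $|G_i'/G_i'(x)-1|\le1/2$ on the disc for all $i<j$. Then $G_j$ is defined on the disc, and (3.1) and (3.2) give $|SG_j|\le C$ there. The differential equation bounds $\nu$ on the disc. If the radius is small enough, this gives the inductive estimate for $G_j$. The estimate implies tameness. ∎

## 4. The renormalization operator

### 4.1. Combinatorics

Let $m$ be large and odd. Put $q=q_m$ and $\theta=\theta_m$. The vectors
$$\gamma=(\theta,Nq),\qquad\gamma'=(-\theta_{m+1},Nq_{m+1})$$
form a basis of $\Gamma$. Let $b(\lambda)$ be the $\gamma'$-coordinate of a point $\lambda$ in this basis.

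**Lemma 3.** There is an a priori $c>0$ with the following property. For each $\tau\in\Sigma$ there is a map $J$ from the singular points onto $\mathbb Z$ such that:

- each fibre is one $\gamma$-orbit, and $J(\lambda+\gamma')=J(\lambda)+N$;
- if $|u(\lambda)-u(\lambda')|\le2c\theta$ and $\lambda$ is lower than $\lambda'$, then $J(\lambda)<J(\lambda')$;
- $|J-Nb|<3N$.

The same $J$ works for all nearby signatures, with $c$ in place of $2c$.

*Proof.* Use the sup norm in the coordinates $(u/\theta,\,s/(Nq))$. Nonzero vectors of $\Gamma$ have norm at least $1$. So at most $N^2$ distances of size at most $1/8$ occur between singular points. Choose $\delta\in\{8^{-1},\dots,8^{-N^2-1}\}$ such that no distance lies in $(\delta/8,\delta]$.

Being within $\delta/8$ is then an equivalence relation. Move each class horizontally, equivariantly, to the abscissa of one of its members. Number the $\gamma$-orbits by increasing $b$ of the moved points. Give the number $0$ to the first orbit with $b\ge0$, and break ties by height modulo $N$.

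The function $b$ is a positive multiple, at most $1$, of $s/(Nq)-u/\theta$. Consider two points at horizontal distance at most $\delta/8$. Either they become vertically aligned, or their vertical distance exceeds $\delta$ while their new horizontal distance is at most $3\delta/8$. In both cases $b$ orders them by height. So the three properties hold with $2c=8^{-N^2-2}$.

The third property is open in $\tau$, because $J-Nb$ is $\Gamma$-invariant. It implies the second for pairs with a large height difference. Only finitely many other pairs remain modulo $\Gamma$. ∎

Call $(I,k)$ a *$j$-chart* if the singular points over $I$ below height $k$ are exactly those over $I$ with $J<j$. If $|I|\le c\theta$, then every $(I,k)$ is a $j$-chart for some $j$, and every $j$ occurs for some $k$.

No singular point separates two $j$-charts over a common interval $I$. By bounded type, their heights differ by at most $C/|I|$. So Lemma 2 applies to the transition between them.

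A *node* for $j$ is a singular point with $J\ge j$ that has no other such point vertically below it. The abscissae of nodes are dense. In a $j$-chart, the leaf of a node is a preimage of an integer under a local analytic diffeomorphism. Its position therefore depends analytically on $(d,F)$.

A *scheme* $e$ consists of $J$ and the following choices. They are made for $0\le j<N$ and extended by $\gamma'$.

- A point $\lambda_j$ with $J(\lambda_j)=j$ and $0\le u(\lambda_j)<\theta$.
- A $\gamma$-periodic sequence of nodes, with abscissae $a_i$, such that $a_{i+M}=a_i+\theta$ and all gaps lie in $(\theta/(2M),\,2\theta/M)$. Here $M=\lceil200/c\rceil$.
- A $\gamma$-periodic sequence of $j$-charts $([a_i-c\theta,a_i+c\theta],k_i)$.

After the chart intervals are halved, the same labels serve for all signatures in a compact neighbourhood $\Sigma_e$ of $\tau$ in $\Sigma$. We take $\Sigma_e$ small enough that $|u(\lambda_j)-u(\lambda_{j+1})|<2\theta$ persists. Finitely many sets $\Sigma_e$ cover $\Sigma$.

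### 4.2. Gluing

Fix $j$. Let $z_i$ be the affine coordinate on line $k_i$ that sends the leaves of nodes $i$ and $i+1$ to $0$ and $1$. Write the transitions along leaves as $z_i=g_i(z_{i+1})$. By Lemmas 1 and 2, the maps $g_i$ are univalent on an a priori disc about $0$, with $|g_i'|\asymp1$ and $g_i(0)=1$. Also $g_{i+M}=g_i$.

**Lemma 4.** There are univalent maps $y_i$ on an a priori neighbourhood of $[0,1]$ such that
$$y_{i+1}=y_i\circ g_i,\qquad y_{i+M}=y_i+1,\qquad y_0(0)=0,\qquad|y_i'|\asymp1 .$$
They are real for real data. They depend holomorphically on $(g_i)$ in a complex ball of a priori radius, subject to $g_i(0)=1$.

*Proof.* On $[0,1]\times[-r_1,r_1]$ put
$$Q_i(s+\mathrm it)=(1-s)\,\mathrm it+s\,g_i(\mathrm it).$$
For small a priori $r_1$, this map is $C^1$-close to $s+\mathrm it\,(1-s+s\,g_i'(0))$. So it is a uniformly bi-Lipschitz embedding, also for nearby complex data.

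Place the $M$ rectangles side by side in $\mathbb C/M\mathbb Z$. Give them the Beltrami coefficients of the $Q_i$, and extend by zero. By the Ahlfors–Bers theorem [AB], there is a quasiconformal solution $\Theta:\mathbb C/M\mathbb Z\to\mathbb C/\mathbb Z$ with $\Theta(0)=0$, depending holomorphically on the data.

The maps $y_i=\Theta(i+Q_i^{-1})$ are conformal. They match through the $g_i$ along the vertical sides, so they extend across these sides. The bounds follow from compactness of normalized quasiconformal maps. Holomorphic dependence follows from Cauchy's formula on the $Q_i$-image of a fixed contour. ∎

The functions $y_i\circ z_i$ define a coordinate $X_j$ on the space of leaves. Subtract a constant so that $X_j$ vanishes on the leaf of $\lambda_j$. The *renormalized chain* is
$$\hat F_j=X_{j+1}\circ X_j^{-1}.$$
Its composition is the first return map to the circle obtained by identifying leaves under $\gamma$. Its signature is $\hat\tau_j=(u(\lambda_j)-u(\lambda_{j+1}))/\theta$, with sum $\theta_{m+1}/\theta_m\in BT_B$. Thus $\hat\tau\in\Sigma$.

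For a $j$-chart $(I,k)$ with $|I|\asymp\theta$, the *chart map* $Y=X_j\circ h_k^{-1}$ is tame on $h_k(\frac12I)$, by Lemmas 2 and 4. Its image has length $\asymp1$. Let $\ell$ be the largest length of an interval $h_k([u,u+\theta])$. Then $Y'\ge1/(C\ell)$, and $\ell\to0$ as $m\to\infty$, uniformly on $\mathcal B$.

Away from $u(\lambda_j)+\theta\mathbb Z$, a $j$-chart is also a $(j+1)$-chart. So $\hat F_j$ is locally tame there.

Near $\lambda_j$, after an integer translation, $\hat F_j=Y_+\circ F_k\circ\Psi$, where $Y_+$ and $\Psi^{-1}$ are chart maps and $\Psi(0)=0$. Put $\kappa(x)=(\Psi(x)/x)^{d_k}$. Then $\hat F_j$ has the form (2.1), with
$$\hat U(x,y)=\frac{Y_+\big(t+y\kappa(x)\,U(\Psi(x),y\kappa(x))\big)-Y_+(t)}{y}. \tag{4.1}$$
The arguments of $U$ here have size at most $C\ell$. The domain of $Y_+$ extends a distance $\asymp\kappa(0)U(0,0)$ on both sides of $t$. Hence $|\hat U|\asymp1$ on an a priori bidisc, once $m$ is large.

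It follows that there are a priori constants $r_0,C_0$ such that, for $m$ large in terms of $\mathcal B$:

$(*)$ The functions $w$ and $\tilde W$ of each $\hat F_j$ are holomorphic and bounded by $C_0$, on the slit strip $|\operatorname{Im}z|<r_0$ and on the bidisc of radius $r_0$ respectively.

### 4.3. The operator

Fix $r=r_0/2$ in the definition of $E$. Define $R_eF$ by (4.1) and (2.2). Let $\mathcal K$ consist of all $(d,F)$ with $\tau\in\Sigma$ that are given by (2.2) from real data satisfying $(*)$. It is compact by Montel's theorem. Applying $(*)$ to a single chain shows that every map in Theorem A has a renormalization in $\mathcal K$.

From now on, let $\mathcal B$ be a real ball of $E$ that contains the $1$-neighbourhood of $\mathcal K$ and all presentations $(t,0,0)$ with $|t|\le2$. Fix $m$ so large that $(*)$ holds on $\mathcal B$ and the complex extensions of all chart maps expand by at least $4$. We impose finitely many further smallness conditions on $\ell$ and $\theta$ below. They involve only $\mathcal K$ and $\mathcal B$, which do not depend on $m$. Constants implied by $O(\cdot)$ may depend on $m$.

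The construction uses finitely many compositions away from singular points, the node positions, Lemma 4 and (4.1). It therefore extends holomorphically in $(d,F)$ to a neighbourhood of $\mathcal K\cap\{\tau\in\Sigma_e\}$. For nearby real chains it is still a change of coordinates on the space of leaves. It factors through restriction from radius $r_0$ to radius $r$, so it is compact. In particular, the images of the unit ball under all the derivatives $DR_e$ on $\mathcal K$ lie in one compact set. **This proves Theorem A(1).**

Suppose $F,\tilde F\in\mathcal B$ present the same chain. Then they have the same chart maps and the same value $U(0,0)$. Formula (4.1) gives
$$\|R_eF-R_e\tilde F\|\le C'\ell\,\|F-\tilde F\|\le\tfrac12\|F-\tilde F\|. \tag{4.2}$$

**Lemma 5.** Suppose a real forward orbit stays sufficiently close to an orbit in $\mathcal K$ and uses the same branches. The exponents may differ slightly. Then the two orbits have the same signatures.

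*Proof.* Use tildes for the nearby orbit. On line $0$ put $\tilde u(x)=\sup_{i\in\mathbb Z}(\tilde f^i(x)-i\tilde\rho)$. This is a nondecreasing function on leaves. The element of $\Gamma$ that shifts $u$ by $P-Q\rho$ shifts $\tilde u$ by $P-Q\tilde\rho$.

The unit translation at level $n$ is such an element, with $(P,Q)=(P^n,Q^n)$ determined by the branches. By closeness, it moves each leaf forward by less than the unit translation of level $n-1$ does. Thus $0\le P^n-Q^n\tilde\rho\le1$. Since $P^n-Q^n\rho\to0$ and $|Q^n|\to\infty$, we get $\tilde\rho=\rho$.

Now $\tilde u-u$ is a $\Gamma$-invariant function on singular points. At level $n$, the $N$ orbits have representatives whose leaves are boundedly many unit translations apart, for both chains. So the oscillation of $\tilde u-u$ is $O(P^n-Q^n\rho)$, which tends to $0$. Hence $\tilde\tau=\tau$. ∎

## 5. Infinitesimal conjugacies

A *tangent orbit* over an orbit $(F^n)$ in $\mathcal K$ is a sequence with $v^{n+1}=DR_{e^n}(F^n)v^n$. The exponents are held fixed, and it suffices to consider real vectors. A dot denotes the derivative in the direction $v^n$.

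A *field* is a family $\alpha=(\alpha_k)$ of bounded $1$-periodic functions that vanish on $\mathbb Z$, with $\alpha_{k+N}=\alpha_k$. We seek fields $\alpha^n$ such that
$$\alpha^n_{k+1}\circ F^n_k=(F^n_k)'\,\alpha^n_k+\dot F^n_k, \tag{5.1}$$
$$\alpha^{n+1}_j\circ Y=Y'\alpha^n_k+\dot Y\qquad\text{for every chart map }Y. \tag{5.2}$$

For a continuous function $f$ put $[f]=\sup_{x,\,s>0}|f(x+s)+f(x-s)-2f(x)|/s$. Call $f$ *little Zygmund* if this quotient is bounded and tends to $0$ uniformly as $s\to0$.

**Lemma 6.** A bounded forward or bi-infinite tangent orbit has equicontinuous fields $\alpha^n$ that satisfy (5.1) and (5.2), with
$$\|\alpha^n\|_\infty=O\Big(\sum_{i\ge0}2^{-i}\|v^{n+i}\|\Big),\qquad[\alpha^n_k]=O(\sup_i\|v^i\|).$$
If $v^i\to0$ as $i\to+\infty$, then each $\alpha^n_k$ is little Zygmund.

*Proof.* Consider one renormalization step. For $x$ on line $k$, let $I$ be the interval of length $c\theta$ centred at its leaf. Let $j$ be the least value of $J$ over $I$ above height $k$, and let $Y$ be the map of the $j$-chart $(I,k)$. Given a field $\hat\alpha$, put
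$$\alpha_k(x)=\big(\hat\alpha_j(Yx)-\dot Y(x)\big)/Y'(x). \tag{5.3}$$
This defines a field, and $\|\alpha\|_\infty\le\frac12\|\hat\alpha\|_\infty+O(\|v\|)$.

Let $Y_1,Y_2$ be the maps used at $x$ and at $F_k(x)$. Then $Y_2\circ F_k=G\circ Y_1$, where $G$ is a composition of at most $C$ maps $\hat F_j$, by Lemma 3. Differentiating this identity gives
$$Y_2'\cdot\big(\alpha_{k+1}\circ F_k-F_k'\alpha_k-\dot F_k\big)=\big(\hat\alpha\circ G-G'\hat\alpha-\dot G\big)\circ Y_1 .$$
So the error of $\alpha$ in (5.1) is at most $C\ell\le\frac12$ times the error of $\hat\alpha$.

Start with the zero field at a level tending to $+\infty$, and apply (5.3) repeatedly. The resulting fields converge uniformly. Their limits satisfy (5.1) and the stated sup bound. Any two chart maps at one point differ by a composition of maps $\hat F_j$. The same computation therefore gives (5.2) for all of them.

Now take a short interval $L$. Apply chart maps $Y_0,\dots,Y_{j-1}$ until its image has definite size. Write $Y^{(i)}$ for the partial compositions, and $Y^*f=f\circ Y/Y'$. On $L$,
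$$\alpha^n=(Y^{(j)})^*\alpha^{n+j}-\sum_{i<j}(Y^{(i)})^*(\dot Y_i/Y_i').$$
The maps are uniformly expanding and uniformly $C^3$. Hence $DY^{(i)}=O(2^{i-j}/|L|)$, and $D^sY^{(i)}=O((DY^{(i)})^s)$ for $s=2,3$.

The first term on the right is $O(|L|\,\|\alpha^{n+j}\|_\infty)$. The $i$-th summand has first derivative $O(\|v^{n+i}\|)$ and second derivative $O(2^{i-j}\|v^{n+i}\|/|L|)$. Since $j$ is comparable to $\log(1/|L|)$, the remaining assertions follow. ∎

**Lemma 7.** Let $(v^n)_{n\le0}$ be a bounded tangent orbit with fields satisfying (5.1) and (5.2). If the fields are holomorphic and uniformly bounded on a fixed strip, then $v^n=0$ for all $n$.

*Proof.* Inverse chart maps are contractions defined on a priori complex neighbourhoods. So (5.2) lets us double the width of the strip, keeping a uniform bound, until it reaches a small a priori width. Let $\|\alpha^n\|$ be the sup norm on that strip.

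Regard $z_i$ as an affine function on line $k_i$, and define $\beta_i$ by $\beta_i\circ z_i=\dot z_i+z_i'\alpha^n_{k_i}$. By (5.1), the leaf of a node moves with velocity $\alpha^n$. Hence $\beta_i(0)=\beta_i(1)=0$. Also $\beta_i''\circ z_i=(\alpha^n_{k_i})''/z_i'$. So $|\beta_i|\le C\ell\|\alpha^n\|$ on the discs used in §4.2.

By (5.1), $\dot g_i=\beta_i\circ g_i-g_i'\beta_{i+1}$. Lemma 4 and Cauchy's estimate give $|\dot y_i|\le C\ell\|\alpha^n\|$. By (5.2), $\alpha^{n+1}$ is given in the coordinate $z_i$ by $\dot y_i+y_i'\beta_i$, up to the constant fixed by $\alpha^{n+1}(0)=0$. Thus
$$\|\alpha^{n+1}\|\le C\ell\|\alpha^n\|\le\tfrac12\|\alpha^n\|.$$
Since the sequence is bounded as $n\to-\infty$, all the fields vanish.

Then $\dot F^n_k=0$, so $F^n+\sigma v^n$ presents the same chain for every real $\sigma$. By (4.2), $\|v^{n+1}\|\le\frac12\|v^n\|$. Hence $v^n=0$. ∎

**Lemma 8.** Let $d=(1,\dots,1)$.

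(a) For $F\in\mathcal K$, a continuous solution of (5.1) is holomorphic and $O(\|v\|)$ on a fixed strip.

(b) The vectors $v$ for which such a solution exists form a subspace $\mathcal Z$ of codimension $N$.

(c) Each bi-infinite itinerary is realized by exactly one orbit in $\mathcal K$.

*Proof.* The $F_k$ are now analytic diffeomorphisms. By Herman's theorem [H], an analytic circle diffeomorphism of bounded type is analytically linearizable. By Arnold's theorem [A], linearizations of maps close to rotations satisfy bounds that are uniform over $BT_B$. By compactness, the $H_k^{\pm1}$ are holomorphic on a fixed strip, with uniform bounds over $\mathcal K$.

In these coordinates, (5.1) reads $\alpha_{k+1}(x+\tau_k)-\alpha_k(x)=f_k(x)$, with $\alpha_k(0)=0$. Fourier series give (a).

Solvability requires one mean-value condition and $N-1$ conditions from the normalizations. These conditions are continuous on $C^\infty$. They are independent, because constant data $(f_k)$ are solvable only when they vanish. The variations coming from $E$ are dense in $C^\infty$. This proves (b).

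For existence in (c), start with a chain of translations at time $-n$, renormalize, and take a limit as $n\to\infty$.

For uniqueness, take two chains in $\mathcal K$ with the same signature. Let $\Delta$ be the distance between their maps $H_k^{-1}$ on a small fixed strip. As functions of $u/\theta$, their coordinates $z_i$ are $C'\theta$-close to affine maps and differ by at most $C'\theta\Delta$. By Lemma 4, the corresponding distance for the renormalized chains is at most $C'\theta\Delta\le\Delta/2$. So two bi-infinite orbits with the same itinerary consist of the same chains. By (4.2), they also have the same presentations. ∎

## 6. The energy argument

In this section, implied constants may also depend on $d$. For a function $f$ on $\mathbb R$ with $[f]<\infty$, and $z=x+\mathrm iy$ in the upper half-plane $\mathbb H$, put
$$\Phi_f(z)=\int_{\mathbb R}\frac{f(t)\,dt}{(t-z)^4},\qquad\omega_f=|\Phi_f|^2y^2\,dx\,dy .$$
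The form $\omega_f$ is unchanged when an affine function is added to $f$. It is natural under affine changes of coordinate, with $f$ regarded as a vector field. We use the standard estimate (see [Z])
$$y^2|\Phi_f|=O\big(\min([f],\ \|f\|_\infty/y)\big). \tag{6.1}$$
If $f$ is little Zygmund, the left side tends to $0$ uniformly as $y\to0$. In particular, $\omega_f$ is at most $O([f]^2)$ times hyperbolic area.

### 6.1. The power map increases energy

For a vector field $a$ with $a(0)=0$, put
$$A_\pm(t)=\frac{a(\pm e^t)}{\pm e^t},\qquad A_{\rm e}=\frac{A_++A_-}2,\qquad A_{\rm o}=\frac{A_+-A_-}2,$$
$$g_a(t)=A_{\rm o}(t)^2+\int_0^1\big(A_{\rm e}(t-s)-A_{\rm e}(t)\big)^2\,ds .$$
For continuous $a$, the function $g_a$ vanishes on $(-\infty,t_0)$ exactly when $a$ is linear on $|x|<e^{t_0}$.

**Lemma 9.** Let $d>1$. Let $a$ be smooth, compactly supported and linear near $0$. Define $b=p_*a$ by $b\circ p_d=p_d'\,a$. Then
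$$\int_{\mathbb H}\omega_b-\int_{\mathbb H}\omega_a\ \ge\ c_d\int_{\mathbb R}g_a ,$$
where $c_d>0$ depends only on $d$.

*Proof.* By Plancherel's theorem, $\int\omega_a$ is a constant multiple of $\int|\xi|^3|\hat a|^2\,d\xi$. It is therefore a constant multiple of the Dirichlet energy of the harmonic extension of $a'$.

The logarithm maps $\mathbb H$ to a strip of width $\pi$. On its boundary, $a'$ becomes $A_\pm+A_\pm'$. Even and odd boundary modes of frequency $\xi$ have energies $2\xi\tanh(\pi\xi/2)$ and $2\xi\coth(\pi\xi/2)$. Hence
$$\int\omega_a=\mathrm{const}\int|\xi|^3\Big(m_{\rm e}(|\xi|)\,|\hat A_{\rm e}|^2+m_{\rm o}(|\xi|)\,|\hat A_{\rm o}|^2\Big)d\xi,$$
$$m_{\rm e}(\xi)=(1+\xi^{-2})\tanh\frac{\pi\xi}2,\qquad m_{\rm o}(\xi)=(1+\xi^{-2})\coth\frac{\pi\xi}2 .$$
Here $\hat A_{\rm e}$ means $\widehat{A_{\rm e}'}/(\mathrm i\xi)$.

The functions associated with $b$ are $d\,A_\pm(t/d)$. So $\int\omega_b$ is given by the same formula, with $m(|\xi|/d)$ in place of $m(|\xi|)$.

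Clearly $m_{\rm o}$ is strictly decreasing. So is $m_{\rm e}$, because
$$\frac{m_{\rm e}'}{m_{\rm e}}=\frac{\pi}{\sinh\pi\xi}-\frac2{\xi(1+\xi^2)},\qquad 2\sinh\pi\xi\ge2\pi\xi+\frac{\pi^3\xi^3}3>\pi\xi(1+\xi^2).$$
Thus both weights $\xi^3(m(\xi/d)-m(\xi))$ are positive for $\xi>0$.

At infinity, both weights are asymptotic to $(d^2-1)\xi$. At zero, the even weight is asymptotic to $\frac\pi2(d-1)\xi^2$, and the odd weight tends to $\frac2\pi(d^3-1)$. So they dominate positive multiples of $\min(1,\xi^2)$ and $1$ respectively. Plancherel's theorem finishes the proof. ∎

### 6.2. Analytic maps almost preserve energy

**Lemma 10.** Let $\phi$ be real, increasing and univalent on $|z|<4$. Let $f,g$ be functions on $\mathbb R$ such that $\phi^*g-f$ extends holomorphically to that disc. Assume fixed bounds for:

- this extension, $\phi$, $\phi'$ and $1/\phi'$;
- $[f]$ and $[g]$, and $|f|$ and $|g|$ on $[-1,1]$.

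Let $T$ be an ideal triangle with vertices in $[-1,1]$ and diameter $l$. Let $T'$ be the ideal triangle spanned by the images of its vertices. Then
$$\int_{T'}\omega_g-\int_T\omega_f=O(l^{3/2}).$$

*Proof.* We may assume that $l$ is small. On $\mathbb H$ put
$$P(z)=\int_{-3}^3\frac{f(t)\,dt}{t-z},\qquad Q(z)=\int_{\phi[-3,3]}\frac{g(t)\,dt}{t-z}.$$
For $|z|<2$ we have $P'''=6\Phi_f+O(1)$ and $Q'''\circ\phi=6\Phi_g\circ\phi+O(1)$. Since $f$ is Hölder, $P=O(1)$ and $P'=O(y^{-1/2})$.

The kernel
$$\frac{\phi'(t)^2}{\phi'(z)(\phi(t)-\phi(z))}-\frac1{t-z}$$
is holomorphic. Together with the hypothesis on $\phi^*g-f$, this shows that $\phi^*Q-P$ extends boundedly and holomorphically to $|z|<2$. The identity
$$(\phi^*Q)'''+2\,S\phi\,(\phi^*Q)'+(S\phi)'\,\phi^*Q=(\phi')^2\,Q'''\circ\phi$$
now gives $(\phi')^2\,\Phi_g\circ\phi=\Phi_f+O(y^{-1/2})$ for $|z|\le1$.

Also $\operatorname{Im}\phi=y|\phi'|(1+O(y^2))$. By (6.1), it follows that $\phi^*\omega_g-\omega_f=O(y^{-1/2})\,dx\,dy$. The integral of this error over $T$ is $O(l^{3/2})$.

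It remains to compare $\phi(T)$ with $T'$. Normalize a side of $T$ to be the unit semicircle. After composition with a real Möbius map, $\phi$ becomes $\psi=\mathrm{id}+O(l^2)$ on $|z|<2$, with $\psi(\pm1)=\pm1$. The function $\psi(e^{\mathrm it})\psi(e^{-\mathrm it})-1$ is even and vanishes at $0$ and $\pi$, so it is $O(l^2\sin^2t)$. The region between the semicircle and its image therefore has hyperbolic area $O(l^2)$. ∎

### 6.3. There are no bounded tangent orbits

**Proposition 11.** Every bounded tangent orbit over a bi-infinite orbit in $\mathcal K$ is zero.

*Proof.* Let $\alpha^n$ be the fields from Lemma 6. If all exponents equal $1$, apply Lemmas 8(a) and 7. So assume that some exponent exceeds $1$.

**Step 1: coordinates at a critical point.** Follow one singular point with exponent $d>1$ through all levels. Centre the coordinates at this point and at its image. Then $F^n\circ\Psi_n^-=\Psi_n^+\circ F^{n+1}$, where the inverse chart maps $\Psi^\pm_n$ fix $0$ and contract a fixed disc by a factor of at least $4$.

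The compositions $\Psi^\pm_{n-i}\circ\dots\circ\Psi^\pm_{n-1}$, divided by their derivatives at $0$, converge geometrically as $i\to\infty$. The limits $\zeta^\pm_n$ are univalent with uniform bounds. They satisfy
$$\zeta_n^\pm\circ\Psi_n^\pm=\mu_n^\pm\,\zeta^\pm_{n+1},\qquad\mu_n^\pm=(\Psi^\pm_n)'(0).$$
The same construction applies to $\Psi^\pm_n+\sigma\dot\Psi^\pm_n$ for small complex $\sigma$. It gives uniformly bounded holomorphic variations $\dot\zeta^\pm_n$.

By (2.1), $\zeta_n^+\circ F^n\circ(\zeta_n^-)^{-1}=p\,e^{Q_n}$, with $Q_n$ and $\dot Q_n$ uniformly Lipschitz. For all $n\in\mathbb Z$ we have $Q_{n+1}(x)=Q_n(\mu^-_nx)+\mathrm{const}$. So every $Q_n$ is constant. The $\dot Q_n$ then satisfy the same relation, so they are constant too.

Absorb these constants and the centring translation into $\zeta^+_n$. Then $\zeta_n^+\circ F^n_k=p\circ\zeta_n^-$, and this identity also holds to first order in the variation. Define $a_n$ and $b_n$ by
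$$a_n\circ\zeta_n^-=\dot\zeta_n^-+(\zeta_n^-)'\alpha^n_k,\qquad b_n\circ\zeta_n^+=\dot\zeta_n^++(\zeta_n^+)'\alpha^n_{k+1}.$$
Equations (5.1) and (5.2) give
$$b_n=p_*a_n,\qquad a_n(\mu_n^-x)=\mu_n^-a_{n+1}(x)+\dot\mu_n^-x .$$

Fix a small $x_0$ such that $[-5x_0,5x_0]$ lies in these coordinate patches, and put $t_0=\log x_0$. For $t\le t_0$,
$$g_{a_{n+1}}(t)=g_{a_n}(t+\log\mu^-_n). \tag{6.2}$$
Let $G_n$ be the sum of $\int_{-\infty}^{t_0}g_{a_n}$ over the singular points with exponent greater than $1$. By (6.2), $G_n$ is nonincreasing in $n$.

**Claim.** We have $\sup_nG_n<\infty$. In the *decaying case*, where $v^n\to0$ as $n\to\pm\infty$, we have $G_n\to0$ as $n\to-\infty$.

Steps 2–5 prove the claim. We work at level $n$ and drop the index.

**Step 2: a conserved quantity.** Fix an offset $\sigma\in[0,1]$ and a small $\varepsilon$ that is a power of $1/2$. Consider the dyadic subdivisions of the $u$-intervals $\sigma+[i,i+1]$, $i\in\mathbb Z$. For a dyadic interval $\Delta$, let $e(f,h;\Delta)$ be the integral of $\omega_f$ over the ideal triangle spanned by the $h$-images of the endpoints and the midpoint of $\Delta$. Put
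$$\mathcal E_k=\sum_{\Delta\bmod1,\ |\Delta|>\varepsilon}e(\alpha_k,h_k;\Delta).$$
We have $\alpha_N=\alpha_0$ and $h_N(u)=h_0(u+\rho)$. Therefore
$$\int_0^1\sum_{k=0}^{N-1}(\mathcal E_{k+1}-\mathcal E_k)\,d\sigma=0. \tag{6.3}$$

We use two symbols for errors. Both denote quantities bounded uniformly in $n,\varepsilon,\sigma$. In the decaying case:

- a *top* error $\mathsf T$ tends to $0$ as $n\to-\infty$, uniformly in $\varepsilon$ and $\sigma$;
- a *bottom* error $\mathsf B$ tends to $0$ as $\varepsilon\to0$ for fixed $n$, uniformly in $\sigma$.

**Step 3: reduction to the power map.** By quasisymmetry, the sum of $|h_k\Delta|^{3/2}$ over the $i$-th dyadic generation decays geometrically in $i$. In the decaying case, $\|\alpha^n\|_\infty+\|v^n\|\to0$ as $n\to-\infty$. By (6.1), the energy of each fixed generation then tends to $0$.

So the errors from any comparison by Lemma 10, made on regions of definite size, sum to $\mathsf T$. In particular, $\mathcal E_{k+1}-\mathcal E_k=\mathsf T$ when $d_k=1$.

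Let $d_k>1$, and let $u_*$ be the leaf of the critical point. Put $h^-=\zeta^-\circ h_k$ and $h^+=p\circ h^-$. Multiply $a$ by a smooth cutoff that equals $1$ on $[-x_0,x_0]$ and is supported in $[-2x_0,2x_0]$. Keep the names $a$ and $b=p_*a$. Both fields have bounded Zygmund seminorm, and both are little Zygmund in the decaying case.

Choose intervals $I_0\subset I_1$ that are unions of dyadic intervals of one fixed generation, such that:

- $h^-(I_0)$ is a definite neighbourhood of $0$ inside $[-x_0/2,x_0/2]$;
- $[-3x_0,3x_0]\subset h^-(I_1)\subset[-4x_0,4x_0]$.

Earlier generations contribute $\mathsf T$, and we omit them from now on.

Apply Lemma 10 in three regions. Off $I_0$, compare $\alpha_k$ with $\alpha_{k+1}$ using $F_k$. On $I_0$, compare $\alpha_k$ with $a$ and $\alpha_{k+1}$ with $b$, using $\zeta^\pm$. On $I_1\setminus I_0$, compare $a$ with $b$ using $p$. This gives
$$\mathcal E_{k+1}-\mathcal E_k=\sum_{\Delta\subset I_1,\ |\Delta|>\varepsilon}\big(e(b,h^+;\Delta)-e(a,h^-;\Delta)\big)+\mathsf T. \tag{6.4}$$

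**Step 4: truncation at the smallest scale.** Put $\varrho=h^-(u_*+\varepsilon)$. Let $\chi_1$ be a smooth cutoff that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Set
$$a_\varepsilon(x)=a(x)-\chi_1(x/\varrho)\big(a(x)-x\,a(\varrho)/\varrho\big),\qquad b_\varepsilon=p_*a_\varepsilon .$$
The field $a_\varepsilon$ is linear on $[-\varrho,\varrho]$. The field $b_\varepsilon$ is the analogous truncation of $b$ at scale $p(\varrho)$. We make three changes to (6.4).

*(i) Replace $a,b$ by $a_\varepsilon,b_\varepsilon$.* The function $f=a-a_\varepsilon$ is supported in $[-2\varrho,2\varrho]$, and $[f]+\|f\|_\infty/\varrho=\mathsf B$. Hence
$$y^2|\Phi_f|\le\mathsf B\,\min(1,\ \varrho^2y^2|z|^{-4}).$$
The minimum has bounded integral with respect to hyperbolic area over $|z|>4\varrho$.

The triangles in (6.4) lie above the semicircles over the gaps of the $\varepsilon$-grid. Only boundedly many of these gaps meet $[-4\varrho,4\varrho]$. So the part of the triangles in $|z|\le4\varrho$ has bounded hyperbolic area. The same estimates hold for $b$. The change therefore costs $\mathsf B$.

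*(ii) Add the terms with $|\Delta|\le\varepsilon$.* Let $|\Delta|=2^{-i}\varepsilon$ and $l=|h^-\Delta|$.

If $h^-\Delta\subset[-\varrho/2,\varrho/2]$, then both energies are $O((l/\varrho)^4)$, because the fields are linear nearby.

Suppose instead that $h^-\Delta$ lies at distance $x\ge\varrho/4$ from $0$, with $x$ comparable to $2^j\varrho$. Subtract a linear field from $a_\varepsilon$ and its push-forward from $b_\varepsilon$, and rescale by $x$ and $p(x)$. Lemma 10 then bounds the difference of energies by $O((l/x)^{3/2})$. For given $i,j$ we have $\sum l/x=O(1)$, and quasisymmetry gives $l/x=O(2^{-(i+j)/C'})$.

Only boundedly many triangles belong to neither case. So the series converges absolutely, with uniformly small tails in $i$ and $j$. Bounded $i,j$ account for boundedly many triangles. Each has diameter $O(\varrho)$, and hence energy $\mathsf B$ by (6.1). The change costs $\mathsf B$.

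*(iii) Add the rest of the half-plane.* Let $\Omega^\pm$ be the complement in $\mathbb H$ of all the triangles over $h^\pm(I_1)$. The supports of the fields lie well inside $h^\pm(I_1)$, and $\Omega^\pm$ approaches them only in boundedly many cusps. Use (6.1) in the cusps, and $|\Phi_f|=O(\|f\|_\infty(1+|z|)^{-4})$ elsewhere. This shows that $\int_{\Omega^+}\omega_{b_\varepsilon}$ and $\int_{\Omega^-}\omega_{a_\varepsilon}$ are $\mathsf T$.

We conclude that $\mathcal E_{k+1}-\mathcal E_k=\mathcal D+\mathsf T+\mathsf B$, where
$$\mathcal D=\int_{\Omega^+}\omega_{b_\varepsilon}-\int_{\Omega^-}\omega_{a_\varepsilon}+\sum_{\Delta\subset I_1}\big(e(b_\varepsilon,h^+;\Delta)-e(a_\varepsilon,h^-;\Delta)\big).$$

**Step 5: positivity.** Mollify the functions $A_\pm$ of $a_\varepsilon$ in the variable $t$. The resulting fields and their push-forwards are averages of rescalings. So they are uniformly Zygmund. They are also smooth, compactly supported and linear near $0$.

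For these smooth fields, $\mathcal D$ is the difference of the total energies, so Lemma 9 applies. The bounds in (ii) and (iii) hold uniformly in the mollification. Dominated convergence and Fatou's lemma give
$$\mathcal D\ \ge\ c_d\int g_{a_\varepsilon}\ \ge\ c_d\int_{1+\log2\varrho}^{t_0}g_a .$$
Insert this in (6.3) and let $\varepsilon\to0$. This proves the claim.

**Step 6: conclusion.** First suppose that $g_{a_n}=0$ on $(-\infty,t_0)$ for all $n$ and all critical points. Then each $a_n$ is linear near $0$. So $\alpha^n$ is uniformly analytic near every singular point with exponent greater than $1$.

Every point enters a smaller such neighbourhood after boundedly many steps of the chain. Until then, the maps are uniformly analytic local diffeomorphisms. By (5.1), the fields are uniformly analytic everywhere. Lemma 7 gives $v=0$.

In general, (6.2) glues the functions $g_{a_n}$ of each critical point into one function on $\mathbb R$. By the claim, this function is integrable. Suppose $\|v^{n_i}\|$ is bounded below along a sequence with $|n_i|\to\infty$. Shift by $n_i$. By compactness, pass to a limit of the orbits, tangent orbits, fields and coordinates.

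The limit is a nonzero bounded tangent orbit. Its functions $g_{a_n}$ vanish, because translates of an integrable function tend to $0$ in $L^1_{\rm loc}$. This contradicts the case just treated.

So we are in the decaying case. The sequence $G_n$ is nonnegative and nonincreasing, and it tends to $0$ as $n\to-\infty$. It therefore vanishes identically, and $v=0$. ∎

## 7. Proofs of the main results

### Hyperbolicity and uniqueness

Let $\mathcal X$ be the compact space of all bi-infinite orbits in $\mathcal K$, with all itineraries and all exponents. For an orbit put $L_n=DR_{e^n}(F^n)$, and define $T$ on $\ell^\infty(\mathbb Z,E)$ by
$$(Tv)^n=v^{n+1}-L_nv^n.$$
By [He, §7.6], $T$ is invertible if and only if the orbit is hyperbolic. The hyperbolicity constants depend only on $\sup\|L_n\|$ and $\|T^{-1}\|$, and the projections depend continuously on $T$.

**A uniform lower bound.** We have $\|v\|=O(\|Tv\|)$, uniformly on $\mathcal X$. Otherwise, take unit vectors $v$ with $Tv\to0$, shifted so that $\|v^0\|\ge1/2$. Compactness of the $L_n$ gives a nonzero bounded tangent orbit in the limit. This contradicts Proposition 11. In particular, all hyperbolic orbits are hyperbolic with the same constants.

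**Continuation in $d$.** Apply the implicit function theorem in $\ell^\infty$ to the equations $F^{n+1}=R_{e^n}(d^n,F^n)$. A hyperbolic orbit continues, analytically and locally uniquely, to all exponents within a uniform distance. By Lemma 5, the continuation has the same signatures. By $(*)$, it lies in $\mathcal K$.

The continuation is again hyperbolic, with the uniform constants. So the orbit continues along every segment in $[1,D]^N$, with constant unstable dimension.

**The unstable dimension is $N$.** By continuation, it suffices to check this at $d=(1,\dots,1)$. Lemma 6 gives $E^s\subset\mathcal Z$.

Let $v\in\mathcal Z\cap E^u$. It has a bounded backward orbit. Formula (5.3) supplies continuous fields satisfying (5.1) and (5.2) at all negative times. Lemmas 8(a) and 7 give $v=0$. Thus $E^s=\mathcal Z$, which has codimension $N$.

**Every orbit is hyperbolic.** First let $x\in\mathcal X$ be recurrent in both time directions. Choose times $-m_i\to-\infty$ and $n_i\to+\infty$ at which its shifts converge to $x$. Repeat the block $L_{-m_i},\dots,L_{n_i-1}$ periodically.

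Every limit of shifts of these periodic sequences, as $i\to\infty$, comes from an orbit in $\mathcal X$. The compactness argument above therefore bounds their operators $T$ below, uniformly for large $i$. On periodic vectors, $T$ is an invertible shift minus a compact operator. So it is invertible there, with uniformly bounded inverse.

Given a bounded sequence $f$, repeat its restriction to the block periodically, solve $Tv=f$, and pass to a limit. This shows that the operator $T$ of $x$ is onto.

Now let $x$ be arbitrary. Choose $x^-$ and $x^+$ in minimal subsets of its backward and forward limit sets, and choose $-m_i$ and $n_i$ accordingly. Both $x^\pm$ are recurrent, so they are hyperbolic with unstable dimension $N$. Let $A$ be a rank $N$ operator that kills $E^s(x^+)$ and maps $E^u(x^+)$ isomorphically onto $E^u(x^-)$. Close the block periodically with $A$ inserted.

The only new limit sequence consists of the past of $x^+$, then $A$, then the future of $x^-$. A bounded solution for it lies in $E^u(x^+)$ just before $A$, and in $E^s(x^-)$ just after. So it vanishes. The preceding argument applies, and $x$ is hyperbolic. **This proves (3).**

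By Lemma 8(c), each itinerary has exactly one orbit at $d=(1,\dots,1)$. Every orbit continues uniquely along the segment from its exponent vector to $(1,\dots,1)$, in both directions. **This proves (2).**

### Convergence and stable manifolds

By compactness, limit points of forward orbits lie on bi-infinite orbits. Let $\delta_n=\|F^n-\tilde F^n\|$ for two forward orbits with the same itinerary. Then $\delta_n\to0$, uniformly over all such pairs. Otherwise a limit would give two distinct bi-infinite orbits with one itinerary.

There is an $n_1$ such that, for all such pairs,
$$\sup_{n\ge n_1}\delta_n\le\tfrac12\sup_{n\ge0}\delta_n .$$
If not, there are pairs and times $n_i\to\infty$ with $\delta_{n_i}>\frac12\sup\delta_n$. Then $\sup\delta_n\to0$. Divide the differences by this supremum and shift by $n_i$. A subsequence converges to a nonzero bounded tangent orbit, contrary to Proposition 11. Iterating the inequality **proves (5).**

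The Hadamard–Perron theorem applies to uniformly analytic maps along a hyperbolic orbit. It shows that the points near $F^0$ whose forward orbits stay close to $(F^n)$ form an analytic graph over $E^s_0$. This graph depends continuously on the orbit. By Lemma 5, its real points have the signature of $F^0$.

Conversely, let a real $\tilde F$ near $F^0$ have that signature. By $(*)$, its orbit lies in $\mathcal K$ after one step. It stays close to $(F^n)$ for a long initial time by continuity, and afterwards by (5). **This proves (4)** and completes the proof of Theorem A. ∎

### Proof of Corollary B

Factor both maps as in §2, and renormalize them into $\mathcal K$ with a common scheme. The chart maps are analytic diffeomorphisms whose domains cover every line. So it suffices to treat two orbits in $\mathcal K$ with one itinerary.

Let $\eta^n=(\tilde H^n)^{-1}\circ H^n$ be the conjugacies. Corresponding chart maps satisfy $\tilde Y\circ\eta^n=\eta^{n+1}\circ Y$. By (5) and compactness, $\eta^n\to\mathrm{id}$. By (5) and analyticity, $Y$ and $\tilde Y$ are $O(\vartheta^n)$-close in $C^2$, for some $\vartheta<1$. Hence
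$$\|\eta^n-\mathrm{id}\|_\infty\le\tfrac12\|\eta^{n+1}-\mathrm{id}\|_\infty+O(\vartheta^n),$$
and so $\|\eta^n-\mathrm{id}\|_\infty=O(\vartheta^n)$.

Given $x=x_0$, put $x_{j+1}=Y_j(x_j)$, using charts centred at $x_j$. For $y$ near $x$, apply the same maps to $[x,y]$ until its image has definite size. This takes $n$ steps, with $n$ comparable to $\log(1/|x-y|)$.

The difference quotient of $\eta^0$ on $[x,y]$ is a product of $n+1$ factors. One is a difference quotient of $\eta^n$, which is $1+O(\vartheta^n)$. For each $j<n$ there is a ratio of mean values of $Y_j'$ and $\tilde Y_j'$. This ratio is $1+O(\vartheta^j)$, and it is within $O(2^{j-n})$ of $Y_j'(x_j)/\tilde Y_j'(\eta^jx_j)$. Splitting the product at $j=n/2$ gives
$$\frac{\eta^0(y)-\eta^0(x)}{y-x}=\prod_{j\ge0}\frac{Y_j'(x_j)}{\tilde Y_j'(\eta^jx_j)}+O(|x-y|^\beta),$$
with $\beta=\beta(N,B,D)>0$.

So $\eta^0$ is differentiable with positive derivative. Exchanging $x$ and $y$ shows that the derivative is $\beta$-Hölder. ∎
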